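\documentclass[a4paper, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\val}[1]{|#1|_{*}}

\title[Singular integrals along polynomial flows]{Multiparameter singular integrals along non-commuting polynomial flows: uniform estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study multiple Hilbert transforms and strong maximal functions in which each monomial $t^\alpha$ drives its own polynomial flow on $\R^n$. No relation between the flows is assumed; they may generate a semisimple group or an infinite dimensional one. The Hilbert transforms turn out to be bounded on $L^p$, uniformly in the coefficients, for exactly the same sets of monomials as in the euclidean case. The maximal functions are always uniformly bounded. The proofs rest on a global smoothing estimate for an arbitrary polynomial family of automorphisms, with constants depending only on degree and dimension, which we obtain by means of valuations.
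\end{abstract}

\maketitle

\section{Introduction}

A singular Radon transform
\[
H_{\gamma,K}f(x) \ = \ \int_{\R^k} f(x\cdot\gamma_t)\,K(t)\,dt
\]
is built from a kernel $K$ and a family of mappings $x\mapsto x\cdot\gamma_t$ of $\R^n$. For Calder\'on--Zygmund kernels there are two basic kinds of estimate. When $\gamma_t$ is translation by a polynomial in a nilpotent Lie group, the bounds are global and depend on the polynomial only through its degree; see \cite{Ch1,RS2}. For more general $\gamma$, the bounds of \cite{CNSW} are local in $x$ and $t$ and depend on $\gamma$. Our purpose is to show that global uniform estimates do not require nilpotency, even in the multiparameter setting.

The basic multiparameter operator is the multiple Hilbert transform
\[
H_{\gamma,\mathcal R}f(x) \ = \ \int_{\mathcal R} f(x\cdot\gamma_t)\,\frac{dt}{t_1\cdots t_k},
\qquad \mathcal R=\{t: 0<a_i\le |t_i|\le b_i\}.
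\]
Its boundedness depends on the monomials present in $\gamma$. Fix a finite set $\Delta\subset\mathbb N_0^k\setminus\{0\}$ and consider the parity condition
\begin{equation}\tag{P}\label{P}
\text{if $E\subseteq\Delta$ and every component of $\textstyle\sum_{\alpha\in E}\alpha$ is odd, then $E$ spans $\R^k$.}
\end{equation}
For $k=2$ this says that each $\alpha\in\Delta$ has an even component. In the following euclidean result, sufficiency comes from Theorem 5.1 of \cite{RS3} and necessity is a computation.

\begin{theorem*}[Ricci--Stein]
Let $x\cdot\gamma_t=x+\sum_{\alpha\in\Delta}c_\alpha t^\alpha v_\alpha$ with fixed vectors $v_\alpha\ne0$, and let $1<p<\infty$. Then $\sup_{c,\mathcal R}\|H_{\gamma,\mathcal R}\|_{L^p\to L^p}<\infty$ if and only if \eqref{P} holds.
\end{theorem*}

Vitturi and Wright \cite{VW} considered the surfaces $(s,t,P(s,t))$ in the Heisenberg group $\mathbb H^1$. There the commutator removes every local obstruction to boundedness, yet they found that uniform $L^2$ bounds hold for the same supports as in the euclidean case. Recently Jeon, Kim and Oh \cite{JKO} extended this to $L^p(\mathbb H^1)$, proved uniform bounds for the maximal function, and characterised the individual polynomials for which the global operator is bounded. We will see that the phenomenon found in \cite{VW} has nothing to do with the Heisenberg group, or indeed with Lie groups.

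By a \emph{polynomial family} of degree at most $d$ we mean bijections $g_t$ of $\R^n$, $t\in\R^k$, with $g_0=\mathrm{id}$, such that $x\cdot g_t$ and $x\cdot g_t^{-1}$ are polynomials in $(x,t)$ of degree at most $d$. The Jacobian of $g_t$ is then a polynomial with polynomial reciprocal, so $g_t$ preserves Lebesgue measure. The family is a \emph{curve} if $k=1$, and a \emph{flow} if in addition $g_sg_t=g_{s+t}$. Unipotent one-parameter subgroups of $SL_n(\R)$ are polynomial flows. So are the shears $(x+sy^2,y)$ and $(x,y+sx^2)$, whose compositions have unbounded degree.

\begin{theorem}\label{main}
For each $\alpha\in\Delta$ let $U_\alpha(s)=\exp(sY_\alpha)$ be a nontrivial polynomial flow on $\R^n$ of degree at most $d$. Set
\[
\gamma_t \ = \ \prod_{\alpha\in\Delta}U_\alpha(c_\alpha t^\alpha),
\]
the product taken in any fixed order, and let $1<p<\infty$. Then
\begin{equation}\label{unif}
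\sup_{c\in\R^\Delta}\ \sup_{\mathcal R}\ \|H_{\gamma,\mathcal R}\|_{L^p(\R^n)\to L^p(\R^n)} \ < \ \infty
\end{equation}
if and only if \eqref{P} holds, and in this case the bound depends only on $n,d,\Delta$ and $p$.

The same is true for $\gamma_t=\exp(\sum c_\alpha t^\alpha Y_\alpha)$, provided that $\exp(\sum u_\alpha Y_\alpha)$ is a polynomial family of degree at most $d$.
\end{theorem}

The last statement contains the sufficiency of the parity condition in \cite{VW} and \cite{JKO}. For the maximal function
\[
\mathcal M_\gamma f(x) \ = \ \sup_{r_1,\dots,r_k>0}\frac1{r_1\cdots r_k}\int_{|t_i|\le r_i}|f(x\cdot\gamma_t)|\,dt
\]
no condition on $\Delta$ is needed. We can also replace flows by arbitrary curves, and Lebesgue measure by any invariant measure.

\begin{theorem}\label{curves}
Let $\gamma_t=\prod_{\alpha\in\Delta}g^\alpha(t^\alpha)$, where the $g^\alpha$ are polynomial curves of degree at most $d$ which preserve a $\sigma$-finite Borel measure $\mu$ on $\R^n$. Suppose either that every $g^\alpha$ is a flow, or that no two elements of $\Delta$ are proportional. Then $\mathcal M_\gamma$ is bounded on $L^p(\mu)$ for $1<p\le\infty$. If \eqref{P} holds, then $H_{\gamma,\mathcal R}$ is bounded on $L^p(\mu)$ for $1<p<\infty$. The bounds depend only on $n,d,\Delta$ and $p$.
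\end{theorem}

For instance, $\mu$ may be right Haar measure on any closed subgroup of $SL_N(\R)$, viewed inside $\R^{N^2}$, and the $g^\alpha$ may be polynomial curves in that subgroup. Both theorems follow from Theorem \ref{general} below, which allows general multiparameter kernels.

The usual route to uniform estimates is to lift to a free nilpotent group with dilations and then transfer. This is not available here, since the group generated by the flows need not be amenable, and iterated commutators can grow without control. We use instead a dichotomy. Either the averages change the size of one of finitely many test polynomials, and then they are small on $L^2$; or they do not, and then the geometry they generate stabilises after $n$ steps.

\medskip
{\bf Notation} Mappings act on the right, so $gh$ means $g$ followed by $h$. With $\pi(g)f(x)=f(x\cdot g)$ we have $\pi(gh)=\pi(g)\pi(h)$. An unadorned $\|\cdot\|$ applied to an operator is its norm on $L^2$. A quantity is \emph{bounded} if it is bounded in terms of $n,d,\Delta,p$ and the constant $L$ introduced below. We write $A\lesssim B$ if $A\le CB$ with $C$ bounded. The exponent $\epsilon>0$ depends on the same parameters and may decrease from line to line.

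\section{The work of Stein and Street and further results}\label{further}

Street \cite{St} and Stein and Street \cite{SS2,SS3} developed the local multiparameter theory for general $\gamma$. For real-analytic $\gamma$ the local maximal function is always bounded. The local singular integral is bounded for every product kernel under an algebraic condition, which Zhang \cite{Z} showed to be necessary. We now formulate a scale invariant version of this condition.

For a polynomial family $g$, write $\pi(g_t)=\sum_\beta t^\beta Z_\beta$ as an operator on polynomials. We call the $Z_\beta$ the \emph{Taylor coefficients} of $g$. By the chain rule,
\[
\sum_i t_i\partial_{t_i}\pi(g_t) \ = \ \Big(\sum_{\beta\neq0}t^\beta X_\beta\Big)\pi(g_t),
\]
where $\sum t^\beta X_\beta$ is a vector field which is polynomial in $(x,t)$ of bounded degree. We call $X_\beta$ the \emph{field} of $g$ of degree $\beta$. It is \emph{pure} if $\beta$ has only one nonzero component. Comparing coefficients gives
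\begin{equation}\label{rec}
|\beta|Z_\beta \ = \ X_\beta+\sum_{\beta'+\beta''=\beta,\ \beta',\beta''\ne0}X_{\beta'}Z_{\beta''}.
\end{equation}
Thus the $Z$'s and the $X$'s are universal homogeneous non-commutative polynomials in one another, with rational coefficients.

Let $G(u)$, $u=(u_\alpha)\in\R^\Delta$, be a polynomial family with fields $X_\beta$, and let $e_\alpha$ be the coordinate vectors of $\R^\Delta$. We consider $\gamma_t=G((t^\alpha)_{\alpha\in\Delta})$ under two conditions.

\smallskip
(A) (Algebraic condition) Each $X_\beta$ is a linear combination, with coefficients of modulus at most $L$, of products of pure fields whose degrees add up to $\beta$. Iterated commutators are examples of such combinations.

(B) (Separation) The multi-indices $a\alpha$ are distinct as $(a,\alpha)$ ranges over the pairs with $X_{ae_\alpha}\ne0$.
\smallskip

The algebraic condition is imposed on $G$ and not on $\gamma$. By \eqref{rec} it holds, with bounded $L$, for $G(u)=\prod g^\alpha(u_\alpha)$, and for $G(u)=\exp(\sum u_\alpha Y_\alpha)$ whenever this is a polynomial family. Condition (B) holds if no two elements of $\Delta$ are proportional. It also holds if each curve $s\mapsto G(se_\alpha)$ is a flow, since then $X_{ae_\alpha}=0$ for $a\ge2$.

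An \emph{amplitude} is a function $\phi$ supported in $Q=[-1,1]^k$ such that $|\phi|\le L$ and $\int|\phi(t+h)-\phi(t)|\,dt\le L|h|$ for all $h$. For $j\in\Z^k$ set
\[
\phi^{(j)}(t)=2^{-j_1-\dots-j_k}\phi(2^{-j_1}t_1,\dots,2^{-j_k}t_k).
\]

\begin{theorem}\label{general}
Let $G$ be a polynomial family of degree at most $d$ which satisfies {\rm(A)} and {\rm(B)} and preserves a $\sigma$-finite Borel measure $\mu$.

{\rm(a)} For $1<p\le\infty$, the operator
\[
\mathcal Mf(x)=\sup_{\nu\in\Z^\Delta}\int_Q\big|f\big(x\cdot G((2^{\nu_\alpha}t^\alpha)_{\alpha\in\Delta})\big)\big|\,dt
\]
is bounded on $L^p(\mu)$.

{\rm(b)} Let $\mathcal J$ be a subgroup of $\Z^k$, and let $K=\sum_j\phi_j^{(j)}$ be a finite sum over $j\in\mathcal J$ with amplitudes $\phi_j$. Suppose that whenever $E\subseteq\Delta$ is orthogonal to a nonzero element of $\mathcal J$, the image of each measure $\phi_j\,dt$ under $t\mapsto(t^\alpha)_{\alpha\in E}$ is zero. Then $H_{\gamma,K}$ is bounded on $L^p(\mu)$ for $1<p<\infty$.

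The bounds depend only on $n,d,\Delta,L$ and $p$.
\end{theorem}

The cancellation condition in (b) is of the type introduced in \cite{RS3}. Suppose that $\mathcal J=\Z^k$ and $\Delta$ is the standard basis. The condition then asks only that $\phi_j$ have mean zero in each variable. In this case (b) is a global, uniform form of the Stein--Street theorem for product kernels.

\begin{remark}
Polynomial dependence cannot be relaxed to rational dependence. The maps $((1+t^2)x,\,y/(1+t^2))$ preserve area, but their maximal function is unbounded on $L^p$ for all $p<\infty$, as one sees in logarithmic coordinates. Nor can (A) be dropped from (b). The group commutator of the two horizontal flows on $\mathbb H^1$ is a central translation by $st$, and its double Hilbert transform is unbounded. We do not know whether $\mathcal M_\gamma$ is uniformly bounded for every polynomial family $\gamma$.
\end{remark}

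Several parts of the argument are borrowed. Taking powers of $T^*T$ goes back to \cite{Ch1,CNSW}, the inclusion--exclusion in Section \ref{steps} to \cite{RS3,SS2}, and the iteration in $p$ to \cite{NSW,DR}. The appendix uses Rota's martingale construction, as in \cite{S}. For maximal functions on nilpotent groups see also \cite{Ch2}. The new ingredient is Proposition \ref{smooth}. In its proof, Lemma \ref{tree} belongs to MacLane's theory \cite{M}, and Lemma \ref{alg} is related in spirit to \cite{HR} and \cite{T}. We prove both lemmas in full.

\section{Initial reductions for the proof of Theorem \ref{general}}\label{reductions}

From now on all families have bounded degree and a bounded number of parameters. Real families preserve $\mu$. Amplitudes may have any bounded constant, so that tensor products of amplitudes are amplitudes.

An operator on polynomials is \emph{controlled} by $g$ if it is a linear combination, with bounded coefficients, of products of boundedly many fields of $g$. A family $h$ is controlled by $g$ if its fields are. By \eqref{rec}, this amounts to control of the Taylor coefficients of $h$ up to any bounded order. The following facts are immediate from the multiplication of formal power series.
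\begin{itemize}
\item Control is transitive, and $g$ controls $g^{-1}$.
\item A family controls its restrictions to coordinate subspaces.
\item A product of boundedly many controlled families, in separate variables, is controlled.
\end{itemize}

All of our $L^2$ estimates come from the next proposition, which requires neither (A) nor (B).

\begin{proposition}\label{smooth}
Let $g$ control $h$, let $\phi$ be an amplitude and let $T=\int\pi(g_t)\phi(t)\,dt$. If $u,u'$ lie in the unit cube and $R=\pi(h_u)-\pi(h_{u'})$, then
\[
\|TR\|+\|T^*R\|+\|RT\| \ \lesssim \ |u-u'|^\epsilon.
\]
\end{proposition}

To pass to $L^p$ we use a standard observation. Suppose that $|H_if|\le H_i^+|f|$, where the $H_i^+$ are positive operators, uniformly bounded on $L^1$. If $\sup_iH_i^+$ is bounded on $L^q$, then interpolation between $L^1(\ell^1)$ and $L^q(\ell^\infty)$ gives
\begin{equation}\label{vv}
\Big\|\big(\textstyle\sum_i|H_if_i|^2\big)^{1/2}\Big\|_r \ \lesssim \ \Big\|\big(\textstyle\sum_i|f_i|^2\big)^{1/2}\Big\|_r,
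\qquad \dfrac1r=\dfrac12+\dfrac1{2q}.
\end{equation}
Starting from $q=\infty$, the iterates of the map $q\mapsto r$ decrease to $1$.

We also need Littlewood--Paley theory along a single curve.

\begin{proposition}\label{LP}
For a polynomial curve $g$ let $S_a=\frac12\int_{-1}^1\pi(g_{2^as})\,ds$ and $D_a=S_{a-1}-S_a$, $a\in\Z$. Then for $1<p<\infty$,
\[
\big\|\sup_aS_a|f|\big\|_p+\Big\|\big(\textstyle\sum_a|D_af|^2\big)^{1/2}\Big\|_p \ \lesssim \ \|f\|_p.
\]
\end{proposition}

For a flow this follows from the classical inequalities on $\R$ by transference. The general case is deduced from Proposition \ref{smooth} in the appendix. Applying the result to $g^{-1}$ gives the same inequality for the adjoints.

\section{Smoothing estimates}\label{smoothing}

In this section we prove Proposition \ref{smooth}. For $v=(t',t)$ in the real cube $B=[-2,2]^{2k}$ put $\theta_v=g_{t'}^{-1}g_t$. The set $\{\theta_v:v\in B\}$ is closed under inversion and contains the identity and the maps $g_t$, $t\in Q$. Given a point $x$, put
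\[
\Gamma(w) \ = \ x\cdot\theta_{v_1}\cdots\theta_{v_n},\qquad w=(v_1,\dots,v_n).
\]
We write $c$ for the list of coefficients of $g$ and $g^{-1}$. Our aim is to express a controlled vector field, at the point $\Gamma(w)$, in terms of the derivatives $\partial_{w_i}\Gamma$. We do this first over a valued field.

\subsection{Valuations}
Let $\K\supset\R$ be a field with a valuation $\val{\cdot}$, written multiplicatively and trivial on $\R$. Let $\OO$ be its valuation ring. For a vector or a polynomial over $\K$, let $\val{\cdot}$ denote the largest value of an entry or coefficient. On polynomials this is multiplicative, so it extends to a valuation on rational functions. By Lagrange interpolation, the value of a polynomial $F$ equals the maximum of $\val{F(w)}$ over the real points $w$ of any cube.

Below, a \emph{seminorm} is multiplicative and ultrametric, and may vanish at nonzero elements.

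\begin{lemma}\label{tree}
Let $\omega_0,\omega_1,\omega_2$ be seminorms on $\LL[\xi]$ which agree on the field $\LL$. If $\omega_0\le\omega_1$ and $\omega_0\le\omega_2$, then $\omega_1\le\omega_2$ or $\omega_2\le\omega_1$.
\end{lemma}

\begin{proof}
We may assume that the three are not all equal. Choose $F$ of least degree at which they do not all agree, and relabel so that $\omega_1(F)\ge\omega_2(F)$. Then $\omega_1(F)>\omega_0(F)$. We claim that for all $H$ and all $H'$ with $\deg H'<\deg F$,
\[
\omega_1(HF+H')=\max\big(\omega_1(HF),\omega_1(H')\big).
\]
Otherwise $\omega_1(HF+H')<\omega_1(HF)=\omega_1(H')$. Then both $\omega_0(HF+H')$ and $\omega_0(HF)$ are smaller than $\omega_1(H')$, and hence so is $\omega_0(H')$. This contradicts the choice of $F$. The claim, division by $F$ and induction on the degree give $\omega_2\le\omega_1$.
\end{proof}

\begin{lemma}\label{alg}
Let $g$ be a polynomial family with coefficients in $\K$. Suppose that $x\in\K^n$ satisfies
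\begin{equation}\label{stat}
\val{\Phi(c,x\cdot\theta_v)} \ \le \ \val{\Phi(c,x)}
\end{equation}
for all $v\in B$ and all polynomials $\Phi$ with integer coefficients. Let $Y$ be a vector field which is an $\OO$-linear combination of products of fields of $g$. Then
\[
Y(\Gamma(w))=\sum_ia_i(w)\,\partial_{w_i}\Gamma(w)
\]
for some rational functions $a_i\in\K(w)$ with $\val{a_i}\le1$.
\end{lemma}

\begin{proof}
\emph{Step 1: stabilisation.} For $y\in\K^n$, $N\geq0$ and $F\in\K[\xi_1,\dots,\xi_n]$, set
\[
\|F\|_{y,N}=\max_{v_1,\dots,v_N\in B}\val{F(y\cdot\theta_{v_1}\cdots\theta_{v_N})}.
\]
This is the value of a polynomial in $(v_1,\dots,v_N)$, so it is a seminorm. It increases with $N$. For $y=x\cdot\theta_v$ we have
\begin{equation}\label{sandwich}
\|F\|_{x,N}\le\|F\|_{y,N+1}\le\|F\|_{x,N+2}=\max_{v'\in B}\|F\|_{x\cdot\theta_{v'},N+1}.
\end{equation}
We show by induction on $i$ that on $\mathcal A_i=\K[\xi_1,\dots,\xi_i]$ the seminorm $\|\cdot\|_{x,N}$ does not depend on $N\ge i$. This is clear for $i=0$.

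Assume it for some $i<n$. Fix $N\ge i$ and $y=x\cdot\theta_v$, and put
\[
\omega_0=\|\cdot\|_{x,N},\qquad\omega_1=\|\cdot\|_{x,N+1},\qquad\omega_2=\|\cdot\|_{y,N+1}.
\]
By \eqref{sandwich} these agree on $\mathcal A_i$, and $\omega_0$ is dominated by the other two. Let $\LL$ be the fraction field of $\mathcal A_i$ modulo their common kernel. Lemma \ref{tree}, applied on $\LL[\xi_{i+1}]$, shows that $\omega_1$ and $\omega_2$ are comparable on $\mathcal A_{i+1}$.

Suppose that $\omega_1\le\omega_2$ there; we show that they are then equal. Restrict to the polynomials in $\mathcal A_{i+1}$ of some fixed degree or less, with the monomial basis. Let $A(y)$ be the matrix sending $F$ to the coefficients of $F(y\cdot\theta_{v_1}\cdots\theta_{v_{N+1}})$. Its entries are integer polynomials in $(c,y)$, and
\[
\omega_1(F)=\val{A(x)F},\qquad\omega_2(F)=\val{A(y)F}.
\]
Let $r$ be the rank of $A(y)$. Choose an $r\times r$ minor $\Phi(c,y)$ of largest value, and let $A'$ be the submatrix formed by its $r$ rows. By Cramer's rule every row of $A(y)$ is an $\OO$-combination of these rows. Hence
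\[
\val{A'(x)F}\le\omega_1(F)\le\omega_2(F)=\val{A'(y)F}.
\]
Since $A'(y)$ maps onto $\K^r$, it follows that $A'(x)=CA'(y)$ for a square matrix $C$ over $\OO$. Then $\Phi(c,x)=\det C\cdot\Phi(c,y)$, so $\det C$ is a unit by \eqref{stat}. Thus $C^{-1}$ has entries in $\OO$, and $\omega_2\le\omega_1$.

In either case, then, $\omega_2\le\omega_1$ on $\mathcal A_{i+1}$. Taking the maximum over $v$ gives $\|\cdot\|_{x,N+2}=\|\cdot\|_{x,N+1}$ on $\mathcal A_{i+1}$. This completes the induction.

\emph{Step 2: lifting.} We have $\|F\|_{x,n}=\val{F\circ\Gamma}$, and by Step 1,
\[
\|\pi(g_t)F\|_{x,n}\le\|F\|_{x,n+1}=\|F\|_{x,n}\qquad(t\in Q).
\]
By Lagrange interpolation in $t$, each Taylor coefficient of $g$ is a contraction for $\|\cdot\|_{x,n}$. By \eqref{rec} so is each field, and therefore so is $Y$. Hence $\partial(F\circ\Gamma)=(YF)\circ\Gamma$ defines a $\K$-derivation of the subfield $\LL_0=\K(\Gamma_1,\dots,\Gamma_n)$ of $\K(w)$, and $\val{\partial f}\le\val f$ on $\LL_0$.

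Choose a maximal set $I$ of indices such that the residues of the $w_i$, $i\in I$, are algebraically independent over the residue field of $\LL_0$. Then
\[
\val{\textstyle\sum_\beta f_\beta w_I^\beta}=\max_\beta\val{f_\beta}\qquad(f_\beta\in\LL_0).
\]
So $\partial$ extends to $\LL_1=\LL_0(w_I)$ with $\partial w_i=0$ for $i\in I$, and still $\val{\partial f}\le\val f$. As the characteristic is zero, $\partial$ extends further to $\K(w)$. There it has the form $\sum a_i\partial_{w_i}$. Applying it to the components of $\Gamma$ gives the identity in the lemma.

Let $a=\max\val{a_i}$, so that $\val{\partial f}\le a\val f$ on $\K(w)$. Suppose that $a=\val{a_i}>1$. Then $i\notin I$, so the residue of $w_i$ is algebraic over the residue field of $\LL_1$. Lift its minimal polynomial to a polynomial $\Xi$ over the valuation ring of $\LL_1$. Then $\val{\Xi(w_i)}<1$, and $\val{\Xi'(w_i)}=1$ because the residue characteristic is zero. Now $\partial(\Xi(w_i))$ is the sum of $\Xi'(w_i)a_i$ and a term of value at most $1$, so it has value $a$. Hence $a\le a\val{\Xi(w_i)}<a$, a contradiction.
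\end{proof}

\subsection{A uniform version over the reals}
Let $\Phi_1,\Phi_2,\dots$ enumerate the integer polynomials in $(c,x)$. For a real polynomial $q$ let $\|q\|$ be the largest modulus of a coefficient.

\begin{lemma}\label{real}
There is a bounded integer $M$ with the following property. Let $g$ be a real polynomial family, $Y$ a vector field controlled by $g$, and $\Lambda\ge2$. Suppose that $x\in\R^n$ satisfies
\begin{equation}\label{good}
\max_{v\in B}|\Phi_l(c,x\cdot\theta_v)| \ \le \ \Lambda\,|\Phi_l(c,x)|\qquad(1\le l\le M).
\end{equation}
Then there are polynomials $q$ and $p_i$ in $w$, of degree at most $M$, such that
\[
q\cdot Y(\Gamma)=\sum_ip_i\,\partial_{w_i}\Gamma,\qquad\|q\|=1,\qquad\|p_i\|\le\Lambda^M.
\]
\end{lemma}

\begin{proof}
Fix the dimensions, the degree and the bounds in the definition of control. Suppose that for every $M$ there is a counterexample $(g^M,Y^M,\Lambda_M,x^M)$. Let $\K$ be the ultrapower of $\R$ along a nonprincipal ultrafilter on $\mathbb N$. The counterexamples define $g,Y,\Lambda,x$ over the ordered field $\K$. The convex subring
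\[
\OO=\{a\in\K:|a|\le\Lambda^N\text{ for some }N\in\mathbb N\}
\]
is a valuation ring containing $\R$ and $\Lambda$.

For each $l$, the inequality in \eqref{good} holds for all $M\ge l$. Hence \eqref{stat} holds. Also $Y$ is an $\OO$-combination of products of fields of $g$. Apply Lemma \ref{alg} and write $a_i=p_i/q$ with a common denominator, normalised so that the largest modulus of a coefficient of $q$ is $1$. The coefficients of the $p_i$ then lie in $\OO$, so they have modulus at most $\Lambda^N$ for some $N\in\mathbb N$.

The identity $qY(\Gamma)=\sum p_i\partial_{w_i}\Gamma$ and these bounds are finitely many equations and inequalities. They therefore hold for the $M$th counterexample for infinitely many $M$. Once $M$ exceeds $N$ and the degrees of $q$ and the $p_i$, we have a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{smooth}}
It suffices to bound $\|TR\|$, since taking adjoints replaces $g$ and $h$ by their inverses. Let $\delta=|u-u'|$, which we may assume lies in $(0,1]$. Mollifying $\phi$ at scale $\tau\le1/2$ changes it by $O(\tau)$ in $L^1$ and produces a function of $C^1$ norm $O(1/\tau)$. Taking $\tau$ to be a small power of $\delta$, we may therefore assume that $\phi$ has bounded $C^1$ norm and is supported in $(-2,2)^k$.

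Put $P=T^*T$. This is the integral of $\pi(\theta_v)$ against a bounded function on $B$. Likewise
\[
P^nf(x)=\int f(\Gamma(w))\Psi(w)\,dw,
\]
where $\Psi\in C^1_c(B^n)$ has bounded $C^1$ norm. We will use Remez's inequality \cite{BG}: a nonzero polynomial of bounded degree on a fixed cube is at most $\eta$ times its maximum modulus only on a set of measure $O(\eta^\epsilon)$.

Let $\mathcal B$ be the set of $x$ where \eqref{good} fails. We first show that
\begin{equation}\label{bad}
\|1_{\mathcal B}P\| \ \lesssim \ \Lambda^{-\epsilon}.
\end{equation}
We may treat one test polynomial $\Phi=\Phi_l(c,\cdot)$ at a time. So assume that on $\mathcal B$,
\[
\Phi^+(x):=\max_{v\in B}|\Phi(x\cdot\theta_v)|>\Lambda|\Phi(x)|.
\]
Split the integral defining $1_{\mathcal B}Pf(x)$ according to whether or not $|\Phi(x\cdot\theta_v)|\le\Lambda^{-1/2}\Phi^+(x)$. Both parts are bounded on $L^1$ and on $L^\infty$. By Remez's inequality the first has $L^\infty$ operator norm $O(\Lambda^{-\epsilon})$. In the second, the point $y=x\cdot\theta_v$ satisfies
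\[
|\Phi(y\cdot\theta_v^{-1})|<\Lambda^{-1/2}|\Phi(y)|.
\]
For fixed $y$, the polynomial $v\mapsto\Phi(y\cdot\theta_v^{-1})$ takes the value $\Phi(y)$ at $v=0$. So this inequality confines $v$ to a set of measure $O(\Lambda^{-\epsilon})$. Since $\mu$ is invariant, the second part has $L^1$ operator norm $O(\Lambda^{-\epsilon})$. Interpolation gives \eqref{bad}.

Now fix $x\notin\mathcal B$ and a bounded smooth function $f$. The vector fields $(\partial_{u_i}\pi(h_u))\pi(h_u)^{-1}$ are polynomials in $u$ of bounded degree, and their coefficients are controlled by $g$. Let $\mathcal Y$ be the bounded collection of these coefficients. Integrating along the segment from $u'$ to $u$, we obtain
\[
Rf=\sum_{Y\in\mathcal Y}\int_0^1b_Y(\sigma)\,Yf_\sigma\,d\sigma,\qquad|b_Y|\lesssim\delta,\quad\sup|f_\sigma|=\sup|f|.
\]
Lemma \ref{real} provides $q_Y$ and $p_{Y,i}$ for each $Y\in\mathcal Y$. Let $\chi_0$ be a smooth function which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $0<\eta\le1$ put $\chi=\prod_Y\chi_0(q_Y/\eta)$. Then $\int_{B^n}|1-\chi|\lesssim\eta^\epsilon$, while
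\[
\Big|\int(Yf_\sigma)(\Gamma)\,\chi\Psi\,dw\Big|
=\Big|\sum_i\int f_\sigma(\Gamma)\,\partial_{w_i}\Big(\frac{p_{Y,i}}{q_Y}\chi\Psi\Big)dw\Big|
\lesssim\Lambda^M\eta^{-2}\sup|f|.
\]
Therefore
\[
|P^nRf(x)|\lesssim(\eta^\epsilon+\delta\Lambda^M\eta^{-2})\sup|f|\qquad(x\notin\mathcal B).
\]
This is a bound for the total variation of a measure, so it holds for all bounded Borel functions $f$. Choose $\eta=\delta^{1/4}$ and $\Lambda=2\delta^{-1/(4M)}$. Interpolating with the trivial $L^1$ bound gives $\|1_{\mathcal B^c}P^nR\|\lesssim\delta^\epsilon$. As $P$ is self-adjoint, \eqref{bad} now yields
\[
\|P^{n+1}R\|\le\|P1_{\mathcal B}\|\,\|P^nR\|+\|P\|\,\|1_{\mathcal B^c}P^nR\|\lesssim\delta^\epsilon.
\]
Finally $P\geq0$ and $\|R\|\le2$, so the spectral theorem gives
\[
\|TR\|^2\lesssim\|PR\|\lesssim\|P^{n+1}R\|^{1/(n+1)}.
\]
This proves Proposition \ref{smooth}. \qed

\section{The proof of Theorem \ref{general} -- the main steps}\label{steps}

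Let $G$ be as in Theorem \ref{general} and put $g^\alpha_s=G(se_\alpha)$. The fields of this curve are the pure fields $X_{ae_\alpha}$. For $F\subseteq\Delta$ and $\nu\in\Z^\Delta$, let
\[
\gamma_t^{F,\nu}=G(u),\qquad u_\alpha=\begin{cases}2^{\nu_\alpha}t^\alpha,&\alpha\in F,\\0,&\alpha\notin F.\end{cases}
\]
Conditions (A) and (B) persist, with the same $L$, if we rescale the variables $u_\alpha$ or set some of them to zero.

\begin{lemma}\label{separate}
For each $\alpha\in F$, the family $\gamma^{F,\nu}$ controls the curve $s\mapsto g^\alpha_{2^{\nu_\alpha}s}$.
\end{lemma}

\begin{proof}
We may take $F=\Delta$ and $\nu=0$. Suppose that $X_{ae_\alpha}\ne0$. The Taylor coefficient of $t^{a\alpha}$ in $\pi(\gamma_t)$ is the sum of the Taylor coefficients $Z_\beta$ of $G$ over all $\beta$ with $\sum_{\alpha'}\beta_{\alpha'}\alpha'=a\alpha$. Using \eqref{rec}, and (A) for the fields which are not pure, expand these into products of pure fields. By (B), the only nonzero term with a single factor is $X_{ae_\alpha}/a$. In all other terms each factor $X_{a'e_{\alpha'}}$ has $|a'\alpha'|<|a\alpha|$. Induction on $|a\alpha|$ shows that every pure field is controlled.
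\end{proof}

\subsection{Deleting a small scale}
A \emph{word} is a product of boundedly many factors of the form $(\gamma_t^{F,\nu})^{\pm1}$ or $(g^\alpha_{2^as})^{\pm1}$, each with its own variables. We say that each $\alpha\in F$ \emph{occurs at level} $\nu_\alpha$ in a factor of the first kind, and that $\alpha$ occurs at level $a$ in a factor of the second kind. To \emph{delete} an occurrence is to set the corresponding $u_\alpha$ to zero in that factor. The \emph{operator} of a word is obtained by applying $\pi$ and integrating against an amplitude in the variables of each factor.

\begin{lemma}\label{delete}
Suppose that $\alpha$ occurs in a word at levels $a$ and $a+N$, where $N\ge1$. Deleting the occurrence at level $a$ changes the operator of the word by $O(2^{-\epsilon N})$ in norm.
\end{lemma}

\begin{proof}
Discard the elements of $\Delta$ which do not occur, and rescale $G$ so that the highest level of each remaining element is $0$. The deletion does not change these highest levels. A word controls each of its factors. So by Lemma \ref{separate}, both the old and the new word control all the pure fields of $G$. By (A) they control $G$. They therefore control the family
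\[
h_{\mathbf u}=G(u^{1})^{\pm1}\cdots G(u^{r})^{\pm1},\qquad\mathbf u=(u^1,\dots,u^r),
\]
which has one factor for each factor of the word, with the same sign.

For each value of the variables, the two words equal $h_{\mathbf u}$ and $h_{\mathbf u'}$, where $\mathbf u,\mathbf u'$ lie in the unit cube and $|\mathbf u-\mathbf u'|\le2^{-N}$. Let $T$ and $T'$ be their operators. Proposition \ref{smooth} and Minkowski's inequality give
\[
\|T-T'\|^2\le\|T^*(T-T')\|+\|T'^*(T-T')\|\lesssim2^{-\epsilon N}.\qedhere
\]
\end{proof}

Conditions (A) and (B) will be used only through this lemma. Since words may contain inverses, everything below applies equally to $G^{-1}$.

\subsection{Inclusion--exclusion}
Let $S_{\alpha,a}$ and $D_{\alpha,a}$ be the operators of Proposition \ref{LP} for the curve $g^\alpha$. Each is the operator of the word $g^\alpha_{2^as}$, with an amplitude of integral $1$ and $0$ respectively. Products over $\alpha$ will be taken in a fixed order. For an amplitude $\phi$, sets $E,F\subseteq\Delta$ and $\lambda\in\Z^E$, define
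\[
T_\nu^F=\int\pi(\gamma_t^{F,\nu})\phi(t)\,dt,\qquad D_\lambda=\prod_{\alpha\in E}D_{\alpha,\lambda_\alpha},
\]
and
\begin{equation}\label{C}
C_\nu^E=\sum_{F\subseteq E}(-1)^{\#(E\setminus F)}\,T_\nu^F\prod_{\alpha\in\Delta\setminus F}S_{\alpha,\nu_\alpha}.
\end{equation}
M\"obius inversion gives
\begin{equation}\label{mobius}
T_\nu^\Delta=\sum_{E\subseteq\Delta}C_\nu^E.
\end{equation}
In each term of \eqref{C}, every $\alpha\in\Delta$ occurs exactly once, at level $\nu_\alpha$. Moreover $C_\nu^E$ \emph{cancels} in each $\alpha\in E$. By this we mean that deleting $\alpha$ from all terms makes the sum vanish; indeed the terms indexed by $F\not\ni\alpha$ and by $F\cup\{\alpha\}$ become opposite. Write $\nu_E=(\nu_\alpha)_{\alpha\in E}$.

\begin{lemma}\label{orth}
Let $E\neq\emptyset$. For $\lambda,\lambda'\in\Z^E$ we have
\begin{align}
\|C_\nu^ED_\lambda\|+\|D_\lambda C_\nu^E\|&\lesssim2^{-\epsilon|\lambda-\nu_E|},\label{o1}\\
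\|D_\lambda D_{\lambda'}^*\|+\|D_\lambda^*D_{\lambda'}\|&\lesssim2^{-\epsilon|\lambda-\lambda'|}.\label{o2}
\end{align}
Furthermore $C_\nu^E=\sum_\lambda C_\nu^ED_\lambda=\sum_\lambda D_\lambda C_\nu^E$, with convergence in norm.
\end{lemma}

\begin{proof}
For \eqref{o1}, choose $\alpha\in E$ with $N=|\lambda_\alpha-\nu_\alpha|$ maximal; we may assume that $N\geq1$. In every term, delete the lower of the two occurrences of $\alpha$. By Lemma \ref{delete} this costs $O(2^{-\epsilon N})$. If $\lambda_\alpha<\nu_\alpha$, the result is zero because the amplitude of $D_{\alpha,\lambda_\alpha}$ has integral zero. If $\lambda_\alpha>\nu_\alpha$, it is zero because $C_\nu^E$ cancels in $\alpha$. The proof of \eqref{o2} is the same.

The two series converge absolutely by \eqref{o1}. The partial sum of the first over $\lambda\in(-N,N]^E$ is
\[
C_\nu^E\prod_{\alpha\in E}(S_{\alpha,-N}-S_{\alpha,N}).
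\]
Expand the product and let $N\to\infty$. A term containing some $S_{\alpha,N}$ tends to zero, by Lemma \ref{delete} and the cancellation in $\alpha$. In the remaining term we delete the factors $S_{\alpha,-N}$ one at a time, and find that it tends to $C_\nu^E$. The second series is treated in the same way.
\end{proof}

Hilbert-space-valued extensions of bounded linear operators on $L^p$ are bounded. We may therefore iterate Proposition \ref{LP} and its adjoint version, and use duality, to obtain for $1<p<\infty$
\begin{equation}\label{square}
\Big\|\big(\textstyle\sum_\lambda|D_\lambda f|^2\big)^{1/2}\Big\|_p\lesssim\|f\|_p,
\qquad
\big\|\sum_\lambda D_\lambda f_\lambda\big\|_p\lesssim\Big\|\big(\sum_\lambda|f_\lambda|^2\big)^{1/2}\Big\|_p.
\end{equation}

\section{The conclusion of the proof of Theorem \ref{general}}

\subsection{The maximal function}
Take $\phi=1_Q$, and let $\mathcal M^Ff=\sup_\nu T_\nu^F|f|$ and $M_\alpha f=\sup_aS_{\alpha,a}|f|$. We argue by induction on $\#\Delta$, the case $\Delta=\emptyset$ being trivial. Thus we may assume that $\mathcal M^F$ is bounded on every $L^p$, $p>1$, when $F\subsetneq\Delta$. By \eqref{C}, for $f\ge0$,
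\[
\mathcal Mf\le\Big(\sum_{\nu\in\Z^\Delta}|C_\nu^\Delta f|^2\Big)^{1/2}+\sum_{F\subsetneq\Delta}\mathcal M^F\prod_{\alpha\notin F}M_\alpha f.
\]
The last sum is bounded on $L^p$. By Lemma \ref{orth}, the square function is at most
\[
\sum_{b\in\Z^\Delta}\mathfrak S_bf,\qquad\mathfrak S_bf=\Big(\sum_\nu|C_\nu^\Delta D_{\nu+b}f|^2\Big)^{1/2}.
\]
By \eqref{o1} and \eqref{o2}, the operators $A_\nu=C_\nu^\Delta D_{\nu+b}$ satisfy
\[
\|A_\nu A_{\nu'}^*\|\lesssim2^{-\epsilon|b|}2^{-\epsilon|\nu-\nu'|}.
\]
Schur's test gives $\|\mathfrak S_bf\|_2\lesssim2^{-\epsilon|b|}\|f\|_2$. So $\mathcal M$ is bounded on $L^2$, and by interpolation on $L^p$ for $p\geq2$.

Suppose now that $\mathcal M$ is bounded on $L^q$. Then \eqref{vv} applies to the operators $C_\nu^\Delta$. Together with \eqref{square} it gives $\|\mathfrak S_bf\|_r\lesssim\|f\|_r$, where $1/r=1/2+1/(2q)$. Interpolating and summing in $b$, we find that $\mathcal M$ is bounded on $L^p$ for $r<p\le2$. Any given $p>1$ is reached after finitely many such steps. This proves (a).

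\subsection{The singular integral}
The adjoint of $H_{\gamma,K}$ is the corresponding operator for $G^{-1}$ and $\overline K$, so we may assume that $1<p\le2$. Put $\nu(j)=(j\cdot\alpha)_{\alpha\in\Delta}$, and let $C_j^E$ denote $C_{\nu(j)}^E$ formed with the amplitude $\phi_j$. A change of variables and \eqref{mobius} give
\[
H_{\gamma,K}=\sum_{E\subseteq\Delta}\sum_jC_j^E.
\]
We may assume that $\mathcal J\neq\{0\}$. If $E$ is orthogonal to a nonzero element of $\mathcal J$, then so is each $F\subseteq E$. The cancellation hypothesis then gives $T^F_{\nu(j)}=0$ for all these $F$, and so $C_j^E=0$.

For every other $E$, the map $j\mapsto\lambda(j):=\nu(j)_E$ is injective on $\mathcal J$. By Lemma \ref{orth},
\[
\sum_jC_j^E=\sum_{a,b\in\Z^E}H_{a,b},\qquad H_{a,b}=\sum_jD_{\lambda(j)+a}\,C_j^E\,D_{\lambda(j)+b}.
\]
The terms of $H_{a,b}$ have norm $O(2^{-\epsilon(|a|+|b|)})$ by \eqref{o1}, and they are almost orthogonal by \eqref{o2}. The Cotlar--Stein lemma gives $\|H_{a,b}\|\lesssim2^{-\epsilon(|a|+|b|)}$.

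By part (a), inequality \eqref{vv} holds for the operators $C_j^E$ for all $1<r\le2$. Together with both inequalities in \eqref{square}, this shows that $H_{a,b}$ is bounded on $L^r$ uniformly in $a$ and $b$. We choose $r<p$, interpolate and sum. This proves (b). \qed

\section{The conclusion of the proofs of Theorems \ref{main} and \ref{curves}}

\subsection{Sufficiency}
As noted in Section \ref{further}, the families $\prod g^\alpha(u_\alpha)$ and $\exp(\sum u_\alpha c_\alpha Y_\alpha)$ which arise in the two theorems satisfy (A) and (B) with bounded constants. Restricting to dyadic $r_i$ shows that $\mathcal M_\gamma f\lesssim\mathcal Mf$, so the maximal estimate follows from Theorem \ref{general}(a).

For the Hilbert transform, a dyadic decomposition gives
\[
\frac{1_{\mathcal R}(t)}{t_1\cdots t_k}=\sum_j\phi_j^{(j)}(t),\qquad\phi_j(t)=\prod_{i=1}^k\frac{1_{I_{i,j_i}}(|t_i|)}{t_i},
\]
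where the $I_{i,j_i}$ are subintervals of $[1/2,1]$. The $\phi_j$ are amplitudes and are odd in each variable.

Assume \eqref{P}, and suppose that $E\subseteq\Delta$ does not span $\R^k$. Then $(1,\dots,1)$ is not in the span of $E$ modulo $2$. So some linear functional on $(\Z/2\Z)^k$ vanishes on $E$ but not at $(1,\dots,1)$. This means that there is $\sigma\in\{\pm1\}^k$ with $\sigma_1\cdots\sigma_k=-1$ and $\sigma^\alpha=1$ for all $\alpha\in E$. The substitution $t_i\mapsto\sigma_it_i$ fixes $(t^\alpha)_{\alpha\in E}$ and changes the sign of $\phi_j$. Hence the cancellation condition of Theorem \ref{general}(b) holds with $\mathcal J=\Z^k$. This proves Theorem \ref{curves} and the sufficiency in Theorem \ref{main}.

\subsection{Necessity}
Let $C$ be the supremum in \eqref{unif} and suppose that it is finite. The polynomial vector fields $Y_\alpha$ are nonzero, so we can choose $x_0,\xi\in\R^n$ with $\xi\cdot Y_\alpha(x_0)\ne0$ for all $\alpha$. Replace $c$ by $\tau c$ and let $\tau\to0$. For either form of $\gamma$ we have, locally uniformly in $y$ and $t$,
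\[
(x_0+\tau y)\cdot\gamma_t=x_0+\tau\Big(y+\sum_\alpha c_\alpha t^\alpha Y_\alpha(x_0)+O(\tau)\Big).
\]
By rescaling and Fatou's lemma, the translation invariant operator associated with $\sum c_\alpha t^\alpha Y_\alpha(x_0)$ has $L^p$ norm at most $C$. Its multiplier is then bounded by $C$. Evaluating the multiplier at $\xi$ and varying $c$, we get
\[
\Big|\int_{\mathcal R}\exp\Big(i\sum_\alpha\zeta_\alpha t^\alpha\Big)\frac{dt}{t_1\cdots t_k}\Big|\le C\qquad\text{for all $\zeta\in\R^\Delta$ and all $\mathcal R$}.
\]
Suppose that $E$ violates \eqref{P}, and let $\eta(s)=se^{-s^2}$. Set $\zeta_\alpha=0$ for $\alpha\notin E$ and integrate against $\prod_{\alpha\in E}\widehat\eta(\zeta_\alpha)$. This shows that
\[
\int_{\mathcal R}\prod_{\alpha\in E}\eta(t^\alpha)\,\frac{dt}{t_1\cdots t_k}
\]
stays bounded as $\mathcal R$ varies. The integrand is positive, and even in each variable. With $t_i=e^{y_i}$ we conclude that $\prod_{\alpha\in E}\eta(e^{\alpha\cdot y})$ is integrable over $\R^k$. But this function is positive, and it is invariant under translation by the nonzero subspace $E^\perp$. This contradiction completes the proof of Theorem \ref{main}. \qed

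\section{Appendix -- proof of Proposition \ref{LP}}

By rescaling $g$, it suffices to prove uniform bounds when $a$ is restricted to $0\le a<\ell M$. Here $M$ is arbitrary and $\ell$ is a bounded integer chosen below. By Proposition \ref{smooth} there are $C_0\geq4$ and $\epsilon_0>0$, independent of $\ell$, such that for $|s|\le2^a$ and all $a'$,
\begin{equation}\label{base}
\|(\pi(g_s^{\pm1})-I)S_{a'}\|+\|S_{a'}(\pi(g_s^{\pm1})-I)\|\le C_02^{-\epsilon_0(a'-a)}.
\end{equation}

Put $B_m=S_{\ell m}$, $\Pi_0=I$ and $\Pi_m=B_1\cdots B_m$ for $1\le m\le M$. We claim that if $\ell$ is large enough, then for $a\ge0$ and $|s|\le2^a$,
\begin{equation}\label{long}
x_m:=\|(\pi(g_s^{\pm1})-I)\Pi_m\|\lesssim2^{-\epsilon_1(\ell m-a)},\qquad\epsilon_1=\epsilon_0/4.
\end{equation}
Indeed $x_0\le2$. For $m\geq1$ we have $\Pi_m=B_m+\sum_{1\le i<m}\Pi_{i-1}(B_i-I)B_m$, so \eqref{base} gives
\[
x_m\le C_02^{-\epsilon_1(\ell m-a)}+C_0\sum_{1\le i<m}x_{i-1}2^{-\epsilon_0\ell(m-i)}.
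\]
Hence $X=\max_mx_m2^{\epsilon_1(\ell m-a)}$ satisfies $X\le C_0+C_0X\sum_{r\ge1}2^{-\epsilon_0\ell r/2}$. We fix $\ell$ so that the last term is at most $X/2$, and the claim follows.

Give $\Omega=\R^n\times[-1,1]^M$ the product of $\mu$ and normalised Lebesgue measure. At $(x,s)\in\Omega$ let $z_0=x$ and $z_m=z_{m-1}\cdot g_{2^{\ell m}s_m}$. Each map $(x,s)\mapsto(z_m,s)$ preserves the measure. Let $\E_m$ be the conditional expectation given $(z_m,s_{m+1},\dots,s_M)$, and set $\E_{M+1}=0$. The $\sigma$-algebras decrease, and they are $\sigma$-finite, so the inequalities of Doob and Burkholder apply \cite{HNVW}. With $Jf(x,s)=f(x)$ we have $\E_mJf=(\Pi_m^*f)(z_m)$, and hence
\[
J^*\E_mJ=\Pi_m\Pi_m^*.
\]
For $1\le m\le M+1$ put $\Theta_m=J^*(\E_{m-1}-\E_m)$. Then $\sum\Theta_m\Theta_m^*=I$, and Burkholder's inequality gives
\begin{equation}\label{burk}
\Big\|\big(\textstyle\sum_m|\Theta_m^*f|^2\big)^{1/2}\Big\|_p\lesssim\|f\|_p.
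\end{equation}

Let $m(a)=\lfloor a/\ell\rfloor$ and $V_a=S_a-\Pi_{m(a)}\Pi_{m(a)}^*$. We claim that
\begin{equation}\label{Va}
\|V_a\Theta_m\|\lesssim2^{-\epsilon|m-m(a)|}.
\end{equation}
We use the fact that for contractions $W_i$, both $\|(W_1\cdots W_r-I)A\|\le\sum\|(W_i-I)A\|$ and $\|A(W_1\cdots W_r-I)\|\le\sum\|A(W_i-I)\|$.

If $m>m(a)$, then $\Theta_m\Theta_m^*\le\Pi_{m-1}\Pi_{m-1}^*$ gives $\|V_a\Theta_m\|\le\|V_a\Pi_{m-1}\|$. Write
\[
V_a=(S_a-I)-(\Pi_{m(a)}\Pi_{m(a)}^*-I).
\]
We apply \eqref{long} to $S_a-I$, and to $B_i-I$ and $B_i^*-I$ for $i\le m(a)$. This gives \eqref{Va}.

If $m\le m(a)$, then \eqref{base} and the adjoint of \eqref{long} give
\[
\|V_a(B_i-I)\|+\|V_a(B_i^*-I)\|\lesssim2^{-\epsilon(m(a)-i)}\qquad(i\le m).
\]
Consequently
\[
\|V_a\Theta_m\|^2\lesssim\|V_a(\Pi_{m-1}\Pi_{m-1}^*-I)\|+\|V_a(\Pi_m\Pi_m^*-I)\|\lesssim2^{-\epsilon(m(a)-m)},
\]
and \eqref{Va} follows in this case too.

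Now expand $V_a=\sum_b(V_a\Theta_{m(a)+b})\Theta_{m(a)+b}^*$. By \eqref{Va} and \eqref{burk},
\begin{equation}\label{Vsq}
\Big\|\big(\textstyle\sum_a|V_af|^2\big)^{1/2}\Big\|_p\lesssim\|f\|_p
\end{equation}
for $p=2$. Whenever \eqref{Vsq} holds, Doob's inequality and $S_a=V_a+J^*\E_{m(a)}J$ show that $\sup_aS_a$ is bounded on $L^p$.

In the other direction, suppose that $\sup_aS_a$ is bounded on $L^q$. The operator $V_a\Theta_m$ is dominated by the positive operator $(S_a+J^*\E_{m(a)}J)J^*(\E_{m-1}+\E_m)$. So \eqref{vv} applies to the family $\{V_a\Theta_{m(a)+b}\}_a$, uniformly in $b$. Interpolating with \eqref{Va}, using \eqref{burk} and summing in $b$, we get \eqref{Vsq} for $r<p\le2$. By iteration, the maximal estimate holds for all $p>1$ and \eqref{Vsq} holds for $1<p\le2$.

The maximal estimate for $g^{-1}$ shows that \eqref{vv} also applies to the adjoints of the $V_a\Theta_m$. By duality the same argument gives \eqref{Vsq} for $2<p<\infty$. Finally,
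\[
D_a=V_{a-1}-V_a+J^*(\E_{m(a-1)}-\E_{m(a)})J.
\]
The square function of the last term is bounded by Burkholder's inequality, since $J^*$ is a contraction on $L^p(\ell^2)$. This completes the proof. \qed

\end{document}
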